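\documentclass[11pt,leqno]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z/2\mathbb Z}
\newcommand{\Met}{\mathbf{Met}}
\newcommand{\Dir}{\mathbf{Dir}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bp}{\mathbf p}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bW}{\mathbf W}
\newcommand{\fl}{\mathfrak l}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\val}{val}
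\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Im}{\operatorname{Im}}

\title{The codimension of $\ZZ$ harmonic spinors\\ with conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A $\ZZ$ harmonic spinor on a closed $3$--manifold is called conical if, at each branch point, some tangent cone vanishes only to order $\frac12$ away from the origin. This holds, for example, if every branch point has order less than one, and it allows the branching locus to be a graph. This article proves that conical $\ZZ$ harmonic spinors occur in codimension at least one, and that every vertex of valence $k$ raises this codimension by at least $\max\{1,k-3\}$. In particular, a generic parameter admits none, and those occurring along a generic path are non-degenerate. The same holds for the spin Dirac operator if only the metric varies. The mechanism is an instability theorem for homogeneous $\ZZ$ harmonic spinors.
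\end{abstract}

\tableofcontents

\section{Introduction}

Divergent sequences of flat $\mathrm{PSL}_2(\C)$ connections, or of Seiberg--Witten monopoles with two spinors, give rise to $\ZZ$ harmonic spinors \cite{Tau13,HW15}. Attempts to extract invariants from such equations rest on two expectations. The first is that $\ZZ$ harmonic spinors exist only along walls of codimension one in the space of parameters \cite{DW21}. The second, conjectured by Taubes, is that generically they branch along smooth links; see \cite[Remark 1.2]{Par23}.

The deformation theory of Takahashi \cite{Tak15}, Parker \cite{Par23}, and He, Parker, and Walpuski \cite{HPW26} confirms the first expectation for non-degenerate spinors. It says nothing about singular branching loci, which might conceivably persist on open sets of parameters. This article proves both expectations for all $\ZZ$ harmonic spinors whose singularities are conical.

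\medskip

Let $X$ be a closed connected oriented $3$--manifold and $\Met$ its space of smooth Riemannian metrics. Fix a positive frame of $TX$. For $g\in\Met$, the Gram--Schmidt process turns it into an orthonormal frame $(e_1,e_2,e_3)$. Let $\gamma(e_1),\gamma(e_2),\gamma(e_3)$ act on $\HH$ by left multiplication with $i,j,k$, and denote the spin connection by $\nabla^g$. Every
\[
 \bp=(g,B)\in\Dir:=\Met\times\Omega^1(X,\Im\HH)
\]
defines a Dirac operator
\begin{equation}\label{Eq_Dirac}
 D_\bp\Phi:=\sum_{a=1}^3\gamma(e_a)\bigl(\nabla^g_{e_a}\Phi+\Phi B(e_a)\bigr).
\end{equation}
Up to isomorphism and the choice of orientation, these are all the Dirac bundles of rank four. The subspace $\Met=\{B=0\}$ gives the spin Dirac operators.

A \textbf{$\ZZ$ harmonic spinor} is a non-zero $\Phi\in W^{1,2}(X,\HH/\{\pm1\})$ with $D_\bp\Phi=0$ almost everywhere. This includes the spinors considered by Taubes. Every such $\Phi$ is continuous. Its \textbf{branching locus} $\Br(\Phi)$ consists of the points near which it has no continuous lift to $\HH$. On the complement, $\Phi$ is a smooth section of $\HH\otimes\fl$ for a Euclidean line bundle $\fl$. Since $\fl$ is arbitrary, the choice of spin structure plays no role.

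A \textbf{cone} is a homogeneous $\ZZ$ harmonic spinor on Euclidean $\R^3$. Every zero $x$ of $\Phi$ has an \textbf{order} $N(x)\in[\frac12,\infty)$. The normalised rescalings of $\Phi$ at $x$ subconverge to cones of degree $N(x)$, the \textbf{tangent cones}.

\begin{definition}
A cone is \textbf{simple} if all its zeros in $\R^3\setminus\{0\}$ have order $\frac12$. The number of rays along which it vanishes is its \textbf{valence}. A $\ZZ$ harmonic spinor is \textbf{conical} if it has at least one simple tangent cone at every branch point. Its \textbf{vertices} are the branch points of order greater than $\frac12$.
\end{definition}

No regularity of $\Br(\Phi)$ is assumed. If every branch point has order less than one, then $\Phi$ is conical. Proposition~\ref{Prop_Vertices} shows that the branching locus of a conical spinor is a finite graph, and that each vertex $x$ has a unique tangent cone and hence a valence $\val(x)$. The tetrahedral cone of Taubes and Wu \cite{TW20} is an example of a vertex of valence four. By the regularity theorem of Li, Parise, and Zhang \cite{LPZ26}, the conical spinors without vertices are precisely the \textbf{non-degenerate} ones: $\Br(\Phi)$ is a smooth link, near which $|\Phi|\asymp\dist(\cdot,\Br(\Phi))^{1/2}$.

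Let $\bP$ be $\Dir$ or $\Met$. A subset of $\bP$ has \textbf{codimension at least $c$} if, for every compact manifold $Y$ with $\dim Y<c$, possibly with boundary, the maps which miss it form a comeager subset of $C^\infty(Y,\bP)$.

\begin{theorem}\label{Thm_Dir}
Let $c\geq1$. The set of those $\bp\in\Dir$ which admit a conical $\ZZ$ harmonic spinor with
\begin{equation}\label{Eq_Codim}
 1+\sum_{x\ \mathrm{vertex}}\max\{1,\val(x)-3\}\geq c
\end{equation}
has codimension at least $c$.
\end{theorem}

It is not necessary to vary the connection.

\begin{theorem}\label{Thm_Met}
Let $c\geq1$. The set of those $g\in\Met$ whose spin Dirac operator admits a conical $\ZZ$ harmonic spinor satisfying \eqref{Eq_Codim} has codimension at least $c$.
\end{theorem}

The cases $c=1$ and $c=2$ read as follows.

\begin{cor}
Let $\bP$ be $\Dir$ or $\Met$.
\begin{enumerate}
\item A generic $\bp\in\bP$ admits no conical $\ZZ$ harmonic spinor.
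\item Along a generic path in $\bP$, every conical $\ZZ$ harmonic spinor is non-degenerate. In particular, every $\ZZ$ harmonic spinor along the path either is non-degenerate or has a branch point of order at least one.
\end{enumerate}
\end{cor}

Here is why vertices are not generic. Section~\ref{Sec_Index} assigns to a simple cone $\phi$ of degree $N$ an \textbf{index} $\iota(\phi)$. It counts the homogeneous infinitesimal deformations of $\phi$, with moving rays, whose degree lies in $[-1,N)$; those of degree $-1$ have weight $\frac12$. Translations account for three of these. The proof shows that each of the others raises the codimension by one. The following ensures that there always are others.

\begin{theorem}\label{Thm_Index}
Every simple cone $\phi$ of degree greater than $\frac12$ and positive valence satisfies
\[
 \iota(\phi)\geq\max\{4,\val(\phi)\}.
\]
\end{theorem}

\begin{remark}
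For non-degenerate spinors, Theorem~\ref{Thm_Dir} follows from \cite{Par23} or \cite[Theorem 1.1]{HPW26}; see also \cite{Tak15,Don21}. The extension to singular branching loci is raised as a problem in \cite[\S1]{HPW26}. Haydys, Mazzeo, and Takahashi \cite{HMT23} study the linear theory for a fixed smoothly embedded graph, and express the index in terms of the spectra of the links. They treat neither the non-linear problem nor a comparison of these spectral terms with the translations. Proposition~\ref{Prop_Linear} is a version of one half of their formula. It is proved again because the edges here need not be smooth up to the vertices. Theorem~\ref{Thm_Met} appears to be new even for non-degenerate spinors; the missing transversality statement is pointed out in \cite[\S4.3.3]{HPW26}.
\end{remark}

\begin{remark}
The results fall short of the two expectations in full generality. They do not cover a branch point at which every tangent cone has a ray of order at least one. Such points can be wild; cf.~the Cantor set examples of Chen and He \cite{CH26} for $1$--forms. Moreover, the lower bounds for the codimension are not claimed to be attained.
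\end{remark}

\begin{remark}
The proof constructs no moduli space and avoids Nash--Moser theory. It cuts the set of solutions into countably many pieces and proves a Lipschitz estimate on each. This strategy comes from the work of Edelen \cite{Ede24}, Li and Wang \cite{LW22}, and Carlotto, Li, and Wang \cite{CLW24} on isolated singularities of minimal submanifolds. Section~\ref{Sec_Loj} adapts the method of Simon \cite{Sim83}. The use of holomorphic sections as destabilising variations has a classical precedent in \cite{MM88}.
\end{remark}

\paragraph{Conventions}
Dimensions are real. The notation $a\lesssim b$ means $a\leq Cb$. Distances between two-valued maps are measured in $\HH/\{\pm1\}$. For sections twisted by $\fl$, the space $H^1$ is formed on the complement of the branching locus. Along a smooth branching locus these sections satisfy Hardy's inequality, and those supported away from it are dense.

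\section{The structure of conical $\ZZ$ harmonic spinors}\label{Sec_Structure}

This section shows that a conical spinor converges to a cone at each vertex, in a sense strong enough to control its edges. It also shows that edges are stable under uniform convergence.

\subsection{Cones and frequency}

Let $y\in S^2$ and let $(e_1,e_2)$ be a positive orthonormal basis of $T_yS^2$. Let $\C$ act on $\HH$ through the complex structure $J:=\gamma(e_2)\gamma(e_1)=-\gamma(y)$. For $n\perp y$ the map $\gamma(n)$ is skew-adjoint and $\C$--anti-linear. Therefore,
\begin{equation}\label{Eq_Isotropic}
 \langle\gamma(n)fc,f'c\rangle=0\qquad\text{for every } f,f'\in\C \text{ and } c\in\HH.
\end{equation}
In polar coordinates $(\rho,y)$ the Euclidean Dirac operator is
\begin{equation}\label{Eq_Polar}
 \rho D=\gamma(y)(\rho\partial_\rho+1-A)\quad\text{with}\quad
 A:=1+\gamma(y)\bigl(\gamma(e_1)\partial_{e_1}+\gamma(e_2)\partial_{e_2}\bigr).
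\end{equation}
The operator $A$ is the Dirac operator of the round sphere. A cone of degree $N$ is identified with its restriction to $S^2$, which satisfies $A\phi=(N+1)\phi$. Direct computation shows that $AJ=-JA$, that $A(A-1)$ is the non-negative Laplacian $\Delta$ acting on components, and that for $\C$--valued functions $f$
\begin{equation}\label{Eq_Leibniz}
 A(fu)=\bar fAu+\gamma(y)\gamma(e_1)(\partial_{e_1}f+J\partial_{e_2}f)u.
\end{equation}
In particular, twisted sections $u\in H^1$ satisfy
\begin{equation}\label{Eq_Bochner}
 \|Au\|^2-\langle Au,u\rangle=\|du\|^2.
\end{equation}

Call a frame together with an $\Im\HH$--valued $1$--form a \textbf{structure}. It defines a Dirac operator by \eqref{Eq_Dirac}, and can be pulled back and rescaled. The frame identifies each tangent space with $\R^3$. Set
\[
 \Phi_{x,r}(y):=\Phi(\exp_x(ry)).
\]
To \textbf{normalise} means to divide by the $L^2(S^2)$ norm. In a sequence of $\ZZ$ harmonic spinors the structures may vary, but they are always assumed to converge in $C^\infty_{\mathrm{loc}}$.

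The following facts are used. For (F1)--(F3) see \cite{Tau14}, \cite{Zha22}, and \cite[\S2]{LPZ26}. Fact (F4) is \cite[Theorems 1 and 2]{LPZ26}.

\begin{itemize}
\item[(F1)] The frequency $N(x,r):=r\int_{\partial B_r(x)}\langle\Phi,\nabla_\nu\Phi\rangle/\int_{\partial B_r(x)}|\Phi|^2$ tends to the order $N(x)$ as $r\to0$. For small $r$, the function $e^{Cr}(1+N(x,r))$ is non-decreasing, with $C$ depending only on bounds for the structure.
\item[(F2)] A sequence $\Phi_n$ which is bounded in $L^2_{\mathrm{loc}}$ subconverges, locally uniformly and in $W^{1,2}_{\mathrm{loc}}$, to a solution of the Dirac equation. If $x_n$ converges, $r_n\to0$, and $N_n(x_n,Rr_n)\to N$ for every $R>0$, then the normalised rescalings at $(x_n,r_n)$ subconverge to a cone of degree $N$.
\item[(F3)] The zero set has Hausdorff dimension at most one, and every zero has order at least $\frac12$. Away from the origin, the orders of the zeros of a cone of degree $N$ lie in $\frac12\mathbb Z\cap[\frac12,N]$. The cones of degree $\frac12$ are the spinors $z^{1/2}c$, with $c\in\HH\setminus\{0\}$ and $z$ the projection to $y^\perp=\C$ for some $y\in S^2$.
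\item[(F4)] Near a zero of order $\frac12$ the zero set is a smooth curve. There are $\alpha,C,r_0>0$ such that every point $x$ of this curve has a cone $\phi_x$ of degree $\frac12$, whose axis is tangent to the curve, with $\sup_{B_1}|r^{-1/2}\Phi_{x,r}-\phi_x|\leq Cr^\alpha$ for $r\leq r_0$.
\end{itemize}
The constants in (F4) are allowed to depend on $\Phi$. The uniformity needed later is derived in Proposition~\ref{Prop_Strong}.

\begin{lemma}\label{Lem_Three}
A simple cone $\phi$ of degree $N>\frac12$ is not invariant under any line of translations. Its components $\langle\phi,c\rangle$, $c\in\HH$, span a space of dimension at least three of $H^1$ eigensections of $\Delta$ on $\fl$ with eigenvalue $N(N+1)$.
\end{lemma}

\begin{proof}
If $\partial_n\phi=0$, then $\phi$ has order $N$ along $\R n$ and is not simple. If the components span at most a plane, then $\phi$ takes values in the span of $c$ and $\gamma(n)c$ for some $c\in\HH$ and $n\in S^2$. This plane is preserved by $\gamma(n)$ and mapped to its orthogonal complement by $\gamma(n^\perp)$. Hence $D\phi=0$ implies $\partial_n\phi=0$.
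\end{proof}

\begin{prop}\label{Prop_Gap}
There is an $\varepsilon>0$ such that no cone has degree in $(\frac12,\frac12+\varepsilon)$.
\end{prop}

\begin{proof}
Suppose that $\phi_n$ are normalised cones of degrees $N_n>\frac12$ with $N_n\to\frac12$. By (F3) they are eventually simple, and a subsequence converges to a cone of degree $\frac12$ with axis $\R y$. The zeros of $\phi_n$ on $S^2$ accumulate only at $\pm y$. Because of the monodromy, there is at least one near each of these two points.

Suppose that $y_n\neq y_n'$ are zeros on $S^2$ at distance $r_n\to0$. By (F1) and (F2), the frequency of $\phi_n$ at $(y_n,Rr_n)$ tends to $\frac12$ for every $R$. Hence the normalised rescalings subconverge to a cone of degree $\frac12$ which vanishes on two distinct parallel lines. This is impossible.

Therefore $\phi_n$ has exactly two zeros on $S^2$, and they converge to $\pm y$. By Lemma~\ref{Lem_Three} and the min-max principle, the third eigenvalue of $\Delta$ on the line bundle branched at $\pm y$ is at most $\frac34$. Separation of variables shows that it is $\frac{15}4$.
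\end{proof}

\subsection{A \L ojasiewicz inequality}\label{Sec_Loj}

Let $\phi$ be a normalised simple cone of degree $N$ and set $\lambda:=N+1$. By (F4), its zero set $P\subseteq S^2$ is finite. Choose a holomorphic stereographic coordinate $z$ centred at each $y\in P$. For small $\zeta\in\C^P$, let $\vartheta_\zeta$ be the diffeomorphism of $S^2$ given near each $y$ by $z\mapsto z+\chi(|z|)\zeta_y$ and by the identity elsewhere. Here $\chi$ is a fixed cut-off function equal to one near zero.

\begin{lemma}\label{Lem_Loj}
There is a $\theta\in(0,\frac12]$ with the following property. If $(\zeta,w)\in\C^P\times H^1$ is close to $(0,\phi)$, $u:=w\circ\vartheta_\zeta^{-1}$ has unit $L^2$ norm, and $n:=\langle Au,u\rangle$, then
\[
 |n-\lambda|^{1-\theta}\lesssim\|(A-n)u\|.
\]
\end{lemma}

\begin{proof}
The operator $A_\zeta:=\vartheta_\zeta^*A\colon H^1\to L^2$ and the quotient $R(\zeta,w):=\langle Au,u\rangle/\|u\|^2$ depend analytically on their arguments. Set $E(\zeta,w):=\|(A_\zeta-R)w\|$. A variation $\dot u$ changes $R$ by $2\langle(A-R)u,\dot u\rangle/\|u\|^2$. A variation of $\zeta$ gives $\dot u=-\partial_Vu$ for a smooth vector field $V$. The resulting formulae hold for $w$ supported away from $P$, and extend by density. Hence $|dR|\lesssim E$ near $(0,\phi)$.

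By \eqref{Eq_Bochner}, $A-\lambda\colon H^1\to L^2$ has a finite-dimensional kernel $K$ and closed range. Denote the orthogonal projections to these by $\Pi$ and $Q$. For $(\zeta,n)$ near $(0,\lambda)$ the map $w\mapsto(Q(A_\zeta-n)w,\Pi w)$ is an isomorphism. Let $W(\zeta,n,k)$ be the preimage of $(0,k)$. The function $f:=R(\zeta,W)$ is analytic on a finite-dimensional space. By \L ojasiewicz's inequality, $|f-\lambda|^{1-\theta}\lesssim|df|$ near $(0,\lambda,\phi)$.

Given $(\zeta,w)$, set $n:=R(\zeta,w)$, $k:=\Pi w$, and $e:=E(\zeta,w)$. Then $\|w-W\|_{H^1}\lesssim e$. Since $E$ is Lipschitz, $E\lesssim e$ on the segment from $w$ to $W$. Consequently, $|f-n|\lesssim e^2$ and $|df|\lesssim e$. The assertion follows.
\end{proof}

Denote by $\sigma$ the distance to the zero set of $\phi$, truncated at one. Say that $\Phi$ is \textbf{$\kappa$--close} to $\phi$ at $(x,r)$ if the following hold over $\frac12\leq\rho\leq2$. The zero set of $\Phi_{x,r}$ is the image of that of $\phi$ under $(\rho,y)\mapsto(\rho,\vartheta_{\zeta(\rho)}y)$ with $\|\zeta\|_{C^1}\leq\kappa$. The pullback $U$ of the normalised rescaling by this map satisfies $|U-\phi|+\sigma^{1/2}|\partial(U-\phi)|\leq\kappa$.

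\begin{lemma}\label{Lem_Flow}
There is a $\kappa>0$ with the following property. Suppose that $\Phi$ has order $N$ at $x$ and is $\kappa$--close to $\phi$ at $(x,r)$ for every $r\in(r_1,r_0]$, with $r_0$ small. Write $\Phi_{x,r}|_{S^2}=b(r)u(r)$ with $b>0$ and $\|u\|=1$. Then the $L^2$ length of the path $u$ and the total variation of $\log(r^{-N}b)$ over $(r_1,r_0]$ are at most
\[
 C\bigl(|N(x,r_0)-N|+r_0\bigr)^\theta.
\]
The constant depends only on $\phi$ and on bounds for the structure.
\end{lemma}

\begin{proof}
Let primes denote derivatives in $s=-\log r$. Set $n:=\langle Au,u\rangle$ and $e:=\|(A-n)u\|$. By hypothesis and interior estimates, the $j$-th derivatives of $u$ are $O(d^{1/2-j})$ for $j\leq2$, with $d$ the distance to its zero set. After rescaling, the coefficients of the Dirac operator are within $O(r)$ of the Euclidean ones. Thus \eqref{Eq_Polar} gives
\[
 (\log b)'=1-n+O(r),\qquad u'=-(A-n)u+O_{L^2}(r),\qquad N(x,r)=n-1+O(r).
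\]
The pointwise bounds justify differentiating under the integral and integrating by parts. Therefore, $n'=2\langle(A-n)u,u'\rangle\leq-e^2+Cr^2$.

Set $G:=n-\lambda+Kr$. If $K$ is large, then $-G'\geq e^2+r$, and $G\geq r$ by (F1). Lemma~\ref{Lem_Loj} gives $G^{1-\theta}\lesssim(-G')^{1/2}$ and $|n-\lambda|\lesssim e$. Hence
\[
 \|u'\|+|(\log(r^{-N}b))'|\lesssim e+r\lesssim(-G')^{1/2}\lesssim-(G^\theta)'.
\]
Integration proves the assertion.
\end{proof}

\subsection{Strong convergence}

\begin{definition}
Suppose that $\Phi_n\to\Phi$ locally uniformly on an open set in which all zeros of $\Phi$ have order $\frac12$. The convergence is \textbf{strong} if the following holds locally in all coordinates $(t,z)\in\R\times\R^2$ in which the zero set of $\Phi$ is $\{z=0\}$. For large $n$, the zero set of $\Phi_n$ is a graph $z=v_n(t)$ of points of order $\frac12$, $v_n\to0$ in $C^1$, and
\[
 |z|^{1/2}\,\bigl|\partial\bigl(\Phi_n(t,z+v_n(t))-\Phi(t,z)\bigr)\bigr|\to0\quad\text{uniformly}.
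\]
\end{definition}

\begin{prop}\label{Prop_Strong}
In the situation of the definition, the convergence is always strong.
\end{prop}

\begin{proof}
By (F1) and (F2), $N_n(y_n,r_n)\to\frac12$ whenever $r_n\to0$ and $y_n$ is a convergent sequence of zeros of $\Phi_n$. By Proposition~\ref{Prop_Gap}, on compact subsets all zeros of $\Phi_n$ eventually have order $\frac12$. For such a zero $y$, with cone $\phi_{n,y}$ as in (F4), set
\[
 \delta_n(y,r):=\sup_{0<r'\leq r}\sup_{B_1}\bigl|r'^{-1/2}(\Phi_n)_{y,r'}-\phi_{n,y}\bigr|\big/\|\phi_{n,y}\|.
\]

\step1{If $\lim_{r\to0}\limsup_n\sup_y\delta_n(y,r)=0$ on compact subsets, then the convergence is strong.}

Let $y_n\to y$ be zeros. Comparing both cones with the rescalings at a small fixed radius shows that $\phi_{n,y_n}\to\phi_y$. Hence, for every $r_n\to0$,
\begin{equation}\label{Eq_Blowup}
 r_n^{-1/2}(\Phi_n)_{y_n,r_n}\to\phi_y
\end{equation}
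locally uniformly, and smoothly away from the axis. The tangent lines of the zero curves therefore converge, so the zero set of $\Phi_n$ is a union of graphs tending to zero in $C^1$. There is at least one because of the monodromy. If there were two, then \eqref{Eq_Blowup}, with $r_n$ their distance at a fixed $t$, would produce a zero of $\phi_y$ off its axis.

The gradient estimate follows from elliptic regularity where $|z|$ is bounded below. Along a sequence with $|z_n|\to0$, it follows from \eqref{Eq_Blowup} with $r_n=|z_n|$, applied to $\Phi_n$ and to $\Phi$. The choices of sign agree because $\{z\neq0\}$ is connected.

\step2{The hypothesis of Step 1 holds.}

Fix a small $\eta>0$ and a relatively compact ball $B$. Let $r_n(y)$ be the supremum of those $r$ with $\delta_n(y,r)\leq\eta$. By (F4),
\[
 m_n:=\inf_y\ r_n(y)/\dist(y,\partial B)>0,
\]
where $y$ ranges over the zeros in $B$. It suffices to rule out that $m_n\to0$ along a subsequence. Suppose this happens. Choose $y_n$ at which the quotient is at most $2m_n$, and set $r_n:=r_n(y_n)\to0$. For large $n$, every zero $y\in B_{r_n}(y_n)$ satisfies $\delta_n(y,r_n/4)\leq\eta$.

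The normalised cones of degree $\frac12$ form a single orbit of the symmetries of $\R^3\times\HH$, so Lemma~\ref{Lem_Flow} holds for all of them with the same constants. If $\eta$ is small enough and $n$ is large, then $\Phi_n$ is $\kappa$--close to the normalisation of $\phi_{n,y_n}$ at $(y_n,r)$ for every $r\leq r_n/12$. Indeed, a sequence of rescaled counterexamples with $\eta\to0$ would contradict Step~1.

Lemma~\ref{Lem_Flow} and (F2) now give $\delta_n(y_n,r_n/12)\to0$. The normalised rescalings at $(y_n,r_n)$ subconverge to a cone of degree $\frac12$. Hence $\delta_n(y_n,2r_n)\to0$ as well. This contradicts $\delta_n(y_n,2r_n)>\eta$.
\end{proof}

\begin{prop}\label{Prop_Vertices}
If $\Phi$ has a simple tangent cone at a branch point $x$ of order $N$, then $r^{-N}\Phi_{x,r}$ converges to a simple cone $\phi_x$ as $r\to0$, strongly on $\R^3\setminus\{0\}$. Its valence is even and positive. If $\Phi$ is conical, then $\Br(\Phi)$ consists of finitely many vertices, finitely many smooth open arcs joining them, and finitely many smooth circles.
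\end{prop}

\begin{proof}
Let $\phi$ be the normalised simple tangent cone, and use the notation of Lemma~\ref{Lem_Flow}. By (F2) and Proposition~\ref{Prop_Strong}, there is a $\kappa'>0$ such that $\Phi$ is $\kappa$--close to $\phi$ at $(x,r)$ whenever $r\leq\kappa'$ and $\|u(r)-\phi\|\leq\kappa'$. Choose $r_0\leq\kappa'$ such that $\|u(r_0)-\phi\|$ and the bound in Lemma~\ref{Lem_Flow} are both less than $\kappa'/2$. By continuity, the lemma applies on all of $(0,r_0]$. Thus $u(r)\to\phi$, and $r^{-N}b(r)$ has a positive limit. The convergence is strong by (F2) and Proposition~\ref{Prop_Strong}.

The monodromy around each ray is $-1$, so the valence is even. If it were zero, then $\Phi$ would have no zeros in a punctured ball around $x$ and would lift continuously. Strong convergence shows that each vertex has a neighbourhood in which $\Br(\Phi)\setminus\{x\}$ consists of $\val(x)$ arcs of points of order $\frac12$. The last assertion follows from (F4) and compactness.
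\end{proof}

\section{The index of a simple cone}\label{Sec_Index}

Let $\phi$ be a simple cone of degree $N=\lambda-1$ with zero set $P\subseteq S^2$.

\subsection{The link operator}

By (F4) and interior estimates, near $y\in P$
\begin{equation}\label{Eq_Leading}
 \phi=z^{1/2}c_y+O(|z|^{1/2+\alpha})\quad\text{with}\quad c_y\neq0,
\end{equation}
and this expansion can be differentiated.

The following is the two-dimensional case of the theory of residues in \cite{BW25}; see \cite[\S\S2.1--2.2]{HPW26}. If $u,Au\in L^2(S^2\setminus P,\HH\otimes\fl)$, then there are unique $\res_yu\in\HH$ such that $u-z^{-1/2}\res_yu$ is $H^1$ near $y$. All residues occur, and
\begin{equation}\label{Eq_Green}
 \langle Au,u'\rangle-\langle u,Au'\rangle=\sum_{y\in P}\langle\gamma(n_y)\res_yu,\res_yu'\rangle
\end{equation}
for certain non-zero $n_y\in T_yS^2$.

\begin{definition}
The \textbf{link operator} $A_\phi$ is the restriction of $A$ to those $u$ with $\res_yu\in\C c_y$ for every $y\in P$.
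\end{definition}

By \eqref{Eq_Isotropic} this residue condition is Lagrangian. Hence $A_\phi$ is self-adjoint, and it has discrete spectrum. Its domain is $J$--invariant. Therefore its spectrum is symmetric and its kernel has even dimension. Denote by $E_I$ the sum of its eigenspaces with eigenvalues in $I\subseteq\R$.

\begin{definition}
The \textbf{index} of $\phi$ is the integer
\[
 \iota(\phi):=\dim E_{(0,\lambda)}+\tfrac12\dim E_{\{0\}}=\tfrac12\dim E_{(-\lambda,\lambda)}.
\]
\end{definition}

\subsection{Proof of Theorem~\ref{Thm_Index}}

\step1{$\iota(\phi)\geq|P|$.}

The meromorphic functions $f$ on $S^2$ with at most simple poles, all in $P$, form a space of dimension $2|P|+2$. By \eqref{Eq_Leibniz} and \eqref{Eq_Leading},
\[
 f\phi\in\dom A_\phi\quad\text{and}\quad A(f\phi)=\lambda\bar f\phi.
\]
In particular, $\|A(f\phi)\|=\lambda\|f\phi\|$. If $f\phi$ is orthogonal to $E_{(-\lambda,\lambda)}$, then this forces $f\phi\in E_{\{\pm\lambda\}}$. It follows that $A(\bar f\phi)=\lambda f\phi$. By \eqref{Eq_Leibniz}, $\bar f$ is holomorphic away from $P$, so $f$ is constant. The projection of these sections to $E_{(-\lambda,\lambda)}$ thus has rank at least $2|P|$.

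Since $|P|$ is even, it remains to prove that $\iota(\phi)\geq4$ if $|P|=2$.

\step2{If $|P|=2$, then $N(N+1)$ is not the lowest eigenvalue of $\Delta$ on $\fl$.}

Choose a great circle through $P$. Trivialise $\fl$ over the two hemispheres so that the transition function is $+1$ on one arc between the points of $P$ and $-1$ on the other. Take the sum and the difference of the restriction of a section to one hemisphere and the reflection of its restriction to the other. This splits the eigenvalue problem into two scalar problems on a hemisphere, each with a Dirichlet condition on one arc and a Neumann condition on the other. Both have a simple lowest eigenvalue. Hence the lowest eigenvalue of $\Delta$ on $\fl$ has multiplicity at most two. The claim follows from Lemma~\ref{Lem_Three}.

\step3{If $|P|=2$, then $\iota(\phi)\geq4$.}

Let $w\in H^1$ be a lowest eigensection of $\Delta$ on $\fl$. By \eqref{Eq_Bochner} and Step~2, every $u=wc$ with $c\in\HH\setminus\{0\}$ satisfies
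\[
 \|Au\|^2-\langle Au,u\rangle<\lambda(\lambda-1)\|u\|^2.
\]
Since $\mu(\mu-1)<\lambda(\lambda-1)$ precisely if $1-\lambda<\mu<\lambda$, this gives $\dim E_{(1-\lambda,\lambda)}\geq4$.

The derivatives $\partial_n\phi$, $n\in\R^3$, are harmonic of degree $N-1$. They satisfy the residue condition by \eqref{Eq_Leading}, and span a space of dimension three by Lemma~\ref{Lem_Three}. Therefore, $\dim E_{\{1-\lambda\}}=\dim E_{\{\lambda-1\}}\geq3$. Altogether $2\iota(\phi)\geq7$. \qed

\section{The linearised operator}\label{Sec_Linear}

\subsection{The product case}

Let $\Sigma=S^2$, with $\phi$ a simple cone. Alternatively, let $\Sigma=\R^2$, with $P=\{0\}$, $\phi=z^{1/2}c_0$, and $A=\gamma(e_3)(\gamma(e_1)\partial_1+\gamma(e_2)\partial_2)$, so that $D=\gamma(e_3)(\partial_t-A)$. Define $A_\phi$ by the same residue condition, and set
\[
 \bW:=H^1(\R,L^2(\Sigma))\cap L^2(\R,\dom A_\phi).
\]

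\begin{lemma}\label{Lem_Product}\leavevmode
\begin{enumerate}
\item For $u\in\bW$ and $\mu\in\R$, $\|(\partial_t+\mu-A)u\|^2=\|\partial_tu\|^2+\|(A-\mu)u\|^2$. If $\Sigma=S^2$ and $\mu\notin\spec A_\phi$, then $\partial_t+\mu-A\colon\bW\to L^2$ is an isomorphism.
\item $\|\res u\|_{H^{1/2}(\R)}\lesssim\|u\|_\bW$, and the kernel of $\res$ is $H^1(\R\times\Sigma)$.
\item If $V$ is a compactly supported Lipschitz vector field near $\R\times P$, tangent to $\Sigma$, then $\partial_V\phi\in\bW$, $\res_y\partial_V\phi=\frac12V(\cdot,y)c_y$, and
\[
 \|\partial_V\phi\|_\bW^2\lesssim\int(|V|^2+|\partial V|^2)|z|^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier transform in $t$ proves (1). Applying \eqref{Eq_Green} to $u'=\chi(|z|/\varepsilon)z^{-1/2}c$ gives
\[
 |\res u|\lesssim\varepsilon^{1/2}\|Au\|+\varepsilon^{-1/2}\|u\|
\]
for sections over $\Sigma$ and $\varepsilon\leq1$. Apply this to the Fourier transform at frequency $\tau$, with $\varepsilon=(1+|\tau|)^{-1}$. Together with \eqref{Eq_Bochner} and its flat analogue this proves (2). Finally, (3) follows from \eqref{Eq_Leading}, $\partial_t\partial_V\phi=\partial_{\partial_tV}\phi$, and $A\partial_V\phi=[A,\partial_V]\phi+\partial_VA\phi$.
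\end{proof}

\subsection{Deformations of the spinor and its edges}\label{Sec_Setup}

Let $\Phi$ be conical, with branching locus $Z$ and vertices $x_1,\dots,x_m$ of orders $N_1,\dots,N_m$. Denote the complements of the vertices in $X$ and $Z$ by $X^\circ$ and $Z^\circ$. Choose a smooth positive function $\rho$ on $X^\circ$ which equals $\dist(\cdot,x_i)$ near $x_i$. For $\beta\in\R^m$, let $\rho^\beta$ denote a smooth positive function which equals $\rho^{\beta_i}$ near $x_i$. Unless stated otherwise, derivatives and integrals refer to the metric $\rho^{-2}g$, which has asymptotically cylindrical ends.

By Proposition~\ref{Prop_Vertices}, a map of the form
\[
 (s,y)\mapsto\exp_{x_i}\bigl(e^{-s}\vartheta_{\zeta(s)}y\bigr),\qquad\zeta,\zeta'\to0\text{ as }s\to\infty,
\]
identifies the end of $(X^\circ,Z^\circ)$ at $x_i$ with that of the cone $\phi_{x_i}$. Under this identification, the coefficients of $\rho D$ and their $y$--derivatives converge to those of \eqref{Eq_Polar}, and
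\begin{equation}\label{Eq_End}
 \rho^{-N_i}\bigl(|\Phi-\phi_{x_i}|+\sigma^{1/2}|\partial(\Phi-\phi_{x_i})|\bigr)\to0.
\end{equation}

Choose thin disjoint tubes around the components of $Z^\circ$, containing no other zeros of $\Phi$. Equip them with coordinates $(t,z)$, with $t$ in $\R$ or in a circle and $z$ in a small disc in $\R^2$. On the ends these are to agree with $(\pm s,z)$, up to a reflection of $z$. In the tubes,
\[
 \rho D=\sum_{j=1}^3a_j\partial_j+a_0,\qquad|\Phi|+|\partial\Phi|\lesssim\rho^N|z|^{-1/2},
\]
and the $a_j$ and their first two $z$--derivatives are bounded.

Extend $v\colon Z^\circ\to\R^2$ to a vector field in the $z$--directions by
\[
 \bar v(t,z):=\chi_0(|z|)\int k(\tau)\,v(t-|z|\tau)\,d\tau.
\]
Here $k\in C_c^\infty(\R)$ has integral one, and $\chi_0$ is a cut-off function equal to one near zero and supported in the tubes. Evidently, $\|\bar v\|_{W^{1,\infty}}\lesssim\|v\|_{C^1}$. By Plancherel's theorem, applied locally in $t$,
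\begin{equation}\label{Eq_Extension}
 \int\rho^{2(N-\beta)}\frac{|\bar v|^2}{|z|}\lesssim\|\rho^{N-\beta}v\|^2_{L^2}\quad\text{and}\quad
 \int\rho^{2(N-\beta)}\frac{|\partial\bar v|^2}{|z|}\lesssim\|\rho^{N-\beta}v\|^2_{H^{1/2}}.
\end{equation}
Set
\[
 \bE_\beta:=\rho^\beta H^1(X\setminus Z,\HH\otimes\fl)\oplus\rho^{\beta-N}H^{1/2}(Z^\circ,\R^2)\quad\text{and}\quad L_\beta:=\rho^\beta L^2(X\setminus Z,\HH\otimes\fl).
\]
For $h=(\xi,v)\in\bE_\beta$ set $\psi_h:=\xi-\partial_{\bar v}\Phi$; cf.~\cite[\S4.3.1]{HPW26}. Since $D\Phi=0$,
\begin{equation}\label{Eq_Linearisation}
 \bD h:=\rho D\psi_h=\rho D\xi-\sum_{j=1}^3a_j\partial_{\partial_j\bar v}\Phi+\sum_{j=1}^3(\partial_{\bar v}a_j)\partial_j\Phi+(\partial_{\bar v}a_0)\Phi.
\end{equation}
By \eqref{Eq_Extension}, both $h\mapsto\psi_h$ and $\bD=\bD_\beta$ are bounded maps $\bE_\beta\to L_\beta$.

The map $h\mapsto\psi_h$ is injective. Indeed, near a point of $Z^\circ$, (F4) gives $|\partial_{\bar v}\Phi|\gtrsim|\bar v||z|^{-1/2}$. If $\psi_h=0$, then $|\bar v|^2|z|^{-3}$ is locally integrable by Hardy's inequality. This forces $v=0$.

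\subsection{An upper bound for the index}

\begin{prop}\label{Prop_Linear}
Let $\beta_i=N_i-\delta$ with $\delta>0$ small. Then $\bD_\beta$ has finite-dimensional kernel and closed range, and
\[
 \dim\coker\bD_\beta\geq\dim\ker\bD_\beta+\sum_{i=1}^m\iota(\phi_{x_i}).
\]
\end{prop}

\begin{proof}
Call $\beta$ regular if $\beta_i+1\notin\spec A_{\phi_{x_i}}$ for every $i$. The index of an operator is allowed to be $-\infty$.

\step1{If $\beta$ is regular, then $\bD_\beta$ has finite-dimensional kernel and closed range.}

For compact $K\subseteq X^\circ$, the seminorm $|h|_K:=\|\xi\|_{L^2(K)}+\|v\|_{L^2(K\cap Z)}$ is compact on $\bE_\beta$. It suffices to prove $\|h\|\lesssim\|\bD h\|+|h|_K$ for smooth compactly supported $h$.

Let $\eta>0$. Choose finitely many cut-off functions $\chi_j$, with overlap bounded independently of $\eta$, whose sum is one near $Z^\circ$ and far out on the ends. Each is to be supported either very close to a point of $Z^\circ$ or very far out on an end. In the first case, let $D_j$ be the principal part of $\rho D$ frozen at that point and $\phi_j$ the cone from (F4). A linear change of coordinates preserving the axis turns this into the product case with $\Sigma=\R^2$. In the second case, let $D_j$ be the operator \eqref{Eq_Polar} and $\phi_j$ the cone at the vertex. Set
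\[
 \psi_j:=\chi_j\xi-\partial_{\chi_j\bar v}\phi_j.
\]
Formula \eqref{Eq_Linearisation} involves only first derivatives of $\Phi$. By (F4), \eqref{Eq_End}, and \eqref{Eq_Extension}, the supports can therefore be chosen such that, for some $K$,
\[
 \sum_j\|D_j\psi_j-\chi_j\bD h\|_{L_\beta}^2\leq\eta^2\|h\|^2+C_\eta|h|_K^2.
\]
By Lemma~\ref{Lem_Product},
\[
 \|\rho^{N-\beta}\chi_jv\|_{H^{1/2}}\lesssim\|D_j\psi_j\|_{L_\beta}+\|\psi_j\|_{L_\beta}.
\]
The constant is uniform along $Z^\circ$ by \eqref{Eq_End}. In the first case the last term is bounded by $C_\eta|h|_K$. In the second case it is bounded by a multiple of $\|D_j\psi_j\|_{L_\beta}$, because $\beta$ is regular. Summing the squares gives
\[
 \|\rho^{N-\beta}v\|_{H^{1/2}}+\|\xi\|_{L_\beta}\lesssim\|\bD h\|+\eta\|h\|+C_\eta|h|_K.
\]
By \eqref{Eq_Linearisation}, $\|\rho D\xi\|_{L_\beta}$ obeys the same bound. By the Weitzenb\"ock formula, so does $\|\rho^{-\beta}\xi\|_{H^1}$. For small $\eta$ the term $\eta\|h\|$ can be absorbed.

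\step2{If $\beta$ and $-2-\beta$ are regular, then $\ind\bD_\beta+\ind\bD_{-2-\beta}\leq0$.}

Let $h\in\bE_\beta$ and $h'\in\bE_{-2-\beta}$. The claim is that
\[
 \int_X\langle D\psi_h,\psi_{h'}\rangle\,\mathrm{vol}_g=\int_X\langle\psi_h,D\psi_{h'}\rangle\,\mathrm{vol}_g.
\]
Both sides are continuous. Thus assume that $h,h'$ are smooth and compactly supported, with $\xi,\xi'$ supported away from $Z$. Integrate by parts on the complement of $\{|z|<\varepsilon\}$. As $\varepsilon\to0$, (F4) allows $\Phi$ to be replaced in the boundary term by its tangent cones $z^{1/2}c$ along $Z^\circ$. All directional derivatives of $z^{1/2}c$ are complex multiples of $c$, and in the limit the normal of the boundary is perpendicular to the axis. Hence the boundary term tends to zero by \eqref{Eq_Isotropic}.

Since $h'\mapsto\psi_{h'}$ is injective, $\dim\ker\bD_{-2-\beta}\leq\dim\coker\bD_\beta$. The same holds with the weights exchanged.

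\step3{If $\beta'<\beta$ are regular, then $\ind\bD_\beta=\ind\bD_{\beta'}-d$. Here $d$ is the total number of eigenvalues of the $A_{\phi_{x_i}}$ in the intervals $(\beta_i'+1,\beta_i+1)$.}

This is the argument of Lockhart and McOwen \cite{LM85}. Far out on the ends, interpolate from $\bD$ to the operators \eqref{Eq_Linearisation} of the cones. By \eqref{Eq_End} the resulting $\tilde\bD$ is arbitrarily close to $\bD$ for both weights, and hence has the same indices.

On a cone, $h\mapsto\rho^{-\beta}\psi_h$ is an isomorphism from $\bE_\beta$ to $\bW$ by Lemma~\ref{Lem_Product}: the residue determines $v$, and the remainder lies in $H^1$. Expand in eigensections of $A_\phi$. If $\psi\in\rho^{\beta'}\bW$ and $\rho D\psi\in L_\beta\cap L_{\beta'}$, then $\psi$ differs from an element of $\rho^\beta\bW$ by a sum of solutions $\rho^{\mu-1}u$ with $A_\phi u=\mu u$ and $\beta'+1<\mu<\beta+1$. Conversely, cut-offs of these solutions lie in $\rho^{\beta'}\bW$ and are independent modulo $\rho^\beta\bW$. Therefore, $\bE_\beta$ has codimension $d$ in
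\[
 \bE^\sharp:=\{h\in\bE_{\beta'}:\tilde\bD h\in L_\beta\}.
\]
The map $\tilde\bD\colon\bE^\sharp\to L_\beta$ has the same kernel as $\tilde\bD_{\beta'}$. Its cokernel injects into that of $\tilde\bD_{\beta'}$ with dense image. Hence both maps have the same index.

\step4{Conclusion.}

Steps 2 and 3, applied to the weights $-1\pm\delta$, give
\[
 2\ind\bD_{-1+\delta}\leq-\sum_i\dim\ker A_{\phi_{x_i}}.
\]
Step 3, applied to the weights $-1+\delta$ and $N-\delta$, completes the proof.
\end{proof}

\section{The proofs of the codimension estimates}

This section proves Theorems~\ref{Thm_Dir} and~\ref{Thm_Met} together. Set $\K:=\R$ if $\bP=\Dir$, and $\K:=\HH$ if $\bP=\Met$. Right multiplication by $\K^\times$ preserves harmonicity, branching loci, and the indices of the vertices. The space $\bP$ is an open subset of a separable Fr\'echet space $T\bP$. Denote the derivative of $D_\bp$ in the direction $f\in T\bP$ by $\dot D_f$.

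\subsection{Variations of the parameter}

For spinors $\Phi,\kappa$ define a symmetric tensor by
\[
 T_{\Phi,\kappa}(n,n):=\langle\gamma(n)\nabla_n\Phi,\kappa\rangle+\langle\gamma(n)\nabla_n\kappa,\Phi\rangle.
\]
Call $g\in\Met$ \textbf{exceptional} if, on some open subset of $X$, its spin Dirac operator has harmonic spinors $\Phi,\kappa$ with $T_{\Phi,\kappa}=0$ and $\langle\Phi,\kappa\rangle\not\equiv0$. The following is proved in Appendix~\ref{Sec_Petri}.

\begin{prop}\label{Prop_Petri}
The exceptional metrics have codimension at least $c$ for every $c$. If $g$ is not exceptional, $\Phi,\kappa$ are harmonic on a ball, $\Phi$ has no zeros, and $T_{\Phi,\kappa}=0$, then $\kappa=\Phi q$ for a constant $q\in\Im\HH$.
\end{prop}

Henceforth, if $\bP=\Met$, then solutions over exceptional metrics are discarded.

\begin{prop}\label{Prop_Transverse}
Let $\Phi$ be conical and $\beta$ as in Proposition~\ref{Prop_Linear}. The sections $\rho\dot D_f\Phi$, $f\in T\bP$, lie in $L_\beta$. The closure of their image in $\coker\bD_\beta$ has codimension at most $\dim\K-1$.
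\end{prop}

\begin{proof}
The first assertion holds because $\Phi\in\rho^\beta H^1$.

Let $\bP=\Dir$. For $c\neq0$ the map $(\Im\HH)^3\to\HH$, $(B_a)\mapsto\sum_a\gamma(e_a)cB_a$, is surjective; cf.~\cite[\S4.3.2]{HPW26}. Hence variations of $B$ produce every smooth section supported away from the zeros of $\Phi$. These are dense in $L_\beta$.

Let $\bP=\Met$. A functional on $L_\beta$ which annihilates the range of $\bD$ is of the form $\int\langle\rho^{-1}\,\cdot\,,\kappa\rangle\,\mathrm{vol}_g$ with $\kappa$ harmonic on $X\setminus Z$. For $f$ compactly supported in $X\setminus Z$, the variation formula of Bourguignon and Gauduchon gives
\begin{equation}\label{Eq_Variation}
 \int\langle\dot D_f\Phi,\kappa\rangle\,\mathrm{vol}_g=-\frac14\int\langle T_{\Phi,\kappa},f\rangle\,\mathrm{vol}_g;
\end{equation}
see \cite{BG92} and \cite[\S3.5, \S4.3.3]{HPW26}. The choice of frames changes $\dot D_f$ by a commutator with $D$, which does not contribute. If the functional annihilates every $\rho\dot D_f\Phi$, then $T_{\Phi,\kappa}=0$. By Proposition~\ref{Prop_Petri} and unique continuation, $\kappa\in\Phi\Im\HH$.
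\end{proof}

\subsection{A Lipschitz estimate}

Let $\mathbf M_m$ be the set of pairs $(\bp,\Phi)$ with $\bp\in\bP$ and $\Phi$ conical with $m$ labelled vertices. Fix a reference metric, with exponential map $\exp^0$ and injectivity radius greater than $r_0$. By Proposition~\ref{Prop_Vertices}, the maps
\begin{equation}\label{Eq_Profile}
 (r,y)\mapsto r^{-N_i}\Phi(\exp^0_{x_i}(ry))
\end{equation}
extend continuously to $[0,r_0]\times S^2$. Give $\mathbf M_m$ the coarsest topology for which the following data are continuous: $\bp$; the spinor $\Phi$ and the maps \eqref{Eq_Profile}, in the uniform topology; the points $x_i$; the orders $N_i$; and $\Br(\Phi)$, in the Hausdorff topology. This topology is metrisable and second-countable. It is fine enough to prevent nearby solutions from resolving a vertex or acquiring new components of the branching locus.

\begin{prop}\label{Prop_Lipschitz}
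For every $(\bp,\Phi)\in\mathbf M_m$ there are a finite-dimensional subspace $F\subseteq T\bP$, an open neighbourhood $\mathcal U$, a bounded map $\Pi\colon\mathcal U\to\R^d$, and a constant $C$ such that
\begin{equation}\label{Eq_Count}
 \dim F-d=1+\sum_{i=1}^m(\iota(\phi_{x_i})-3)
\end{equation}
and, for every $(\bp',\Phi')\in\mathcal U$,
\begin{equation}\label{Eq_Lipschitz}
 \|\bp'-\bp\|_{C^1}\leq C\bigl(\dist_{C^1}(\bp'-\bp,F)+|\Pi(\bp',\Phi')-\Pi(\bp,\Phi)|\bigr).
\end{equation}
The data $(F,\mathcal U,\Pi,C)$ can be taken from a countable collection independent of $(\bp,\Phi)$.
\end{prop}

\begin{proof}
The proof has three steps.

\step1{Choice of $F$ and $\Pi$.}

Choose a ball $U$ whose closure contains no zero of $\Phi$. Spinors close to $\Phi$ lift to $\HH$ over $U$. Choose a bounded $\K$--linear map $\pi_0\colon L^2(U,\HH)\to\K$ with $\pi_0(\Phi)\neq0$. The normalisation $\hat\Phi':=\Phi'\pi_0(\Phi')^{-1}$ is continuous near $(\bp,\Phi)$, and over $U$ it does not depend on the lift. Replacing every spinor by its normalisation, assume that $\pi_0=1$ on all of them.

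Carry out the construction of Section~\ref{Sec_Setup} with tubes disjoint from $U$, and with $\beta$ as in Proposition~\ref{Prop_Linear}. Set $k:=\dim\ker\bD$. By unique continuation and the injectivity of $h\mapsto\psi_h$, an element $(\xi,v)$ of the kernel is determined by $\xi|_U$. The kernel contains $(\Phi q,0)$ for $q\in\K$. Hence there is a bounded linear map $\pi\colon L^2(U,\HH)\to\R^{k-\dim\K}$ such that $(\pi_0,\pi)$ is injective on the kernel. Choose charts around the vertices and set
\[
 \Pi(\bp',\Phi'):=(\pi(\hat\Phi'),x_1',\dots,x_m')\in\R^d,\qquad d=k-\dim\K+3m.
\]

By Propositions~\ref{Prop_Linear} and~\ref{Prop_Transverse}, there is a subspace $F$ with
\[
 \dim F=k+\sum_i\iota(\phi_{x_i})-\dim\K+1
\]
which $f\mapsto\rho\dot D_f\Phi$ maps injectively to $\coker\bD$. This gives \eqref{Eq_Count}. Moreover, for $h=(\xi,v)\in\bE_\beta$ and $f\in F$,
\begin{equation}\label{Eq_Coercive}
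 \|h\|+|f|\lesssim\|\bD h+\rho\dot D_f\Phi\|_{L_\beta}+|\pi_0(\xi)|+|\pi(\xi)|,
\end{equation}
because the right-hand side comes from an injective operator with closed range.

The conditions on $\pi_0$, $\pi$, and a basis of $F$ are open, so these can be taken from countable dense sets. The ball, the charts, and $\mathcal U$ can be taken from countable bases, and $C$ can be an integer. It remains to prove \eqref{Eq_Lipschitz} for large $n$ along every sequence $(\bp_n,\Phi_n)\to(\bp,\Phi)$, with a constant independent of the sequence.

\step2{Comparison of $\Phi_n$ with $\Phi$.}

Let $\ell_n$ be the sum of the distances between corresponding vertices $x_{n,i}$ and $x_i$. Choose diffeomorphisms $T_n$, equal to the identity on $U$ and to $\exp^0_{x_{n,i}}\circ(\exp^0_{x_i})^{-1}$ on a fixed neighbourhood of $x_i$, whose distance to the identity is $O(\ell_n)$ in every $C^j$.

The spinors $\Phi_n\circ T_n$ converge uniformly to $\Phi$. Since the maps \eqref{Eq_Profile} converge, for every $r_n\to0$
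\[
 r_n^{-N_{n,i}}(\Phi_n\circ T_n)_{x_i,r_n}\to\phi_{x_i}\quad\text{on }\R^3\setminus\{0\}.
\]
Apply Proposition~\ref{Prop_Strong} to both kinds of limit. It shows that the zero set of $\Phi_n\circ T_n$ in the tubes is a graph $z=v_n(t)$, with $\|v_n\|_{C^1(Z^\circ)}\to0$. For large $n$ there are no branch points in $X^\circ$ outside the tubes. Near the vertices this holds because the cones have no further zeros. Elsewhere it holds because $\Br(\Phi_n)\to Z$.

The map $\Xi_n(t,z):=(t,z+\bar v_n(t,z))$, extended by the identity, is a bi-Lipschitz homeomorphism of $X^\circ$ which is smooth away from $Z$. The composition $T_n\circ\Xi_n$ maps $X\setminus Z$ onto $X\setminus\Br(\Phi_n)$. The group $\pi_1(X\setminus Z)$ is generated by finitely many loops, which by (F3) can be chosen to avoid the zeros of $\Phi$. By uniform convergence, $u_n:=\Phi_n\circ T_n\circ\Xi_n$ eventually has the same monodromy as $\Phi$ along these loops. Thus $u_n$ is a section of $\HH\otimes\fl$. Fix its sign by $\pi_0(u_n)=1$, and set
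\[
 \xi_n:=u_n-\Phi\quad\text{and}\quad h_n:=(\xi_n,v_n).
\]
On unit segments of the ends, the $H^1$ norm of $u_n$ is $O(\rho^{N_{n,i}})$. Since eventually $N_{n,i}>\beta_i$, it follows that $h_n\in\bE_\beta$.

\step3{The equation satisfied by $h_n$.}

Choose $f_n\in F$ closest to $\bp_n-\bp$ in $C^1$, and set
\[
 \varepsilon_n:=\dist_{C^1}(\bp_n-\bp,F)+\ell_n.
\]
Both $f_n$ and $\varepsilon_n$ tend to zero. The spinor $\Phi_n\circ T_n$ is annihilated by a first order operator whose coefficients are within $O(\varepsilon_n+|f_n|^2)$ of those of $\rho D+\rho\dot D_{f_n}$.

Set $\omega_n:=|\bar v_n|+|\partial\bar v_n|$; it tends to zero uniformly. Pulling back by $\Xi_n$ replaces the principal coefficients $a$ of $\rho D$ by $(a\circ\Xi_n)\,d\Xi_n^{-1}$, and $a_0$ by $a_0\circ\Xi_n$. These differ from the original coefficients by $O(\omega_n)$. Their Taylor expansions in $\bar v_n$ have remainders $O(\omega_n^2)$. The linear terms, applied to $\Phi$, are exactly the terms involving $\bar v_n$ in \eqref{Eq_Linearisation}. Therefore, pointwise,
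\begin{align*}
 |\bD h_n+\rho\dot D_{f_n}\Phi|\lesssim{}&(\omega_n+|f_n|+\varepsilon_n)(|\xi_n|+|\partial\xi_n|)\\
 &+(\omega_n^2+|f_n|^2+\varepsilon_n)(|\Phi|+|\partial\Phi|).
\end{align*}
By \eqref{Eq_Extension},
\[
 \|\bD h_n+\rho\dot D_{f_n}\Phi\|_{L_\beta}\leq o(1)(\|h_n\|+|f_n|)+C\varepsilon_n.
\]
Since $\pi_0(\xi_n)=0$, the estimate \eqref{Eq_Coercive} gives $|f_n|\lesssim\varepsilon_n+|\pi(\Phi_n)-\pi(\Phi)|$ for large $n$. This proves \eqref{Eq_Lipschitz}.
\end{proof}

\subsection{Proof of Theorems~\ref{Thm_Dir} and~\ref{Thm_Met}}

Consider the pairs $(\bp,\Phi)\in\bigcup_m\mathbf M_m$ which satisfy \eqref{Eq_Codim}. Sort them into countably many classes according to the data $(F,\mathcal U,\Pi,C)$ assigned by Proposition~\ref{Prop_Lipschitz}. By \eqref{Eq_Count} and Theorem~\ref{Thm_Index}, $\dim F-d\geq c$ for each class.

Fix a class. The estimate \eqref{Eq_Lipschitz} holds for any two of its members. It persists on the closure $\tilde S\subseteq\bP\times\R^d$ of the set of their images $(\bp,\Pi(\bp,\Phi))$. Since $\Pi$ is bounded, the projection $S\subseteq\bP$ of $\tilde S$ is closed.

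Let $Y$ be a compact manifold with $\dim Y<c$. The maps $Y\to\bP$ which miss $S$ form an open set. To see that it is dense, let $\Gamma\in C^\infty(Y,\bP)$. If $f,f'\in F$, and $(\Gamma(y)+f,q)$ and $(\Gamma(y')+f',q')$ lie in $\tilde S$, then \eqref{Eq_Lipschitz} gives
\[
 |f-f'|\lesssim\dist(y,y')+|q-q'|.
\]
The set of those $f\in F$ for which $\Gamma+f$ meets $S$ is thus a Lipschitz image of a subset of $Y\times\R^d$. It has measure zero because $\dim Y+d<\dim F$. Hence $\Gamma+f$ misses $S$ for arbitrarily small $f$.

Intersect these open dense sets over all classes. If $\bP=\Met$, then also intersect with the comeager set of maps which miss the exceptional metrics. This proves both theorems. \qed

\appendix

\section{Exceptional metrics}\label{Sec_Petri}

This appendix proves Proposition~\ref{Prop_Petri}. The case $\kappa=\Phi$ of the equation $T_{\Phi,\kappa}=0$ was analysed by Maier \cite{Mai97}.

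Let $\Phi,\kappa$ be harmonic on a ball, with $\Phi$ nowhere zero and $T_{\Phi,\kappa}=0$. By \eqref{Eq_Variation} these conditions are conformally invariant. Pass to the metric $\tilde g=|\Phi|^2g$, for which the corresponding spinor has unit length, and keep the notation. Write
\[
 \nabla_n\Phi=\gamma(\alpha n)\Phi\quad\text{and}\quad\kappa=f\Phi+\gamma(W)\Phi,
\]
with an endomorphism $\alpha$, a vector field $W$, and $f=\langle\Phi,\kappa\rangle$. The equation $D\Phi=0$ says that $\alpha$ is symmetric and trace-free. If $\gamma(W)\Phi=\Phi q$, then
\[
 \Phi\,\partial_nq=\gamma(\nabla'_nW)\Phi\quad\text{with}\quad\nabla_n'W:=\nabla_nW+2W\times\alpha n.
\]
In particular, the connection $\nabla'$ is flat. Using $\gamma(a)\gamma(b)=-\langle a,b\rangle+\gamma(a\times b)$, one finds
\[
 \nabla_n\kappa=\bigl(\partial_nf-\langle W,\alpha n\rangle\bigr)\Phi+\gamma\bigl(f\alpha n+\nabla_n'W-W\times\alpha n\bigr)\Phi.
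\]
Hence $T_{\Phi,\kappa}=0$ amounts to $\langle\nabla_n'W,n\rangle=-2f\langle\alpha n,n\rangle$, and $D\kappa=0$ implies $\sum_ae_a\times\nabla'_{e_a}W=-\nabla f$. Together these give
\begin{equation}\label{Eq_W}
 \nabla'_nW=-2f\alpha n-\tfrac12\nabla f\times n.
\end{equation}
If $g$ is not exceptional, then $f=0$ and $q$ is constant. This proves the second assertion.

Suppose now that $f(x)\neq0$. Apply $d^{\nabla'}$ to \eqref{Eq_W}. Since $\nabla'$ is flat, this expresses $f\,d^\nabla\alpha$ as a polynomial in $f,\nabla f,\nabla^2f$, and $\alpha$. Flatness also expresses the curvature $R$ of $\tilde g$ as a polynomial in $d^\nabla\alpha$ and $\alpha$. Therefore, near $x$, there is a universal polynomial $Q$ with
\begin{equation}\label{Eq_R}
 R=Q(f^{-1},f,\nabla f,\nabla^2f,\Phi,\nabla\Phi).
\end{equation}

Differentiate \eqref{Eq_R} $j$ times and evaluate at $x$. The tensors $\nabla^{j+2}f$ and $\nabla^{j+1}\Phi$ are determined by their symmetrisations, by lower derivatives, and by the $\nabla^iR$ with $i<j$. The Dirac equation determines the symmetrisation of $\nabla^{j+1}\Phi$ from the same lower order data, up to a homogeneous polynomial solution of the Euclidean Dirac equation of degree $j+1$. These solutions form a space of dimension $4(j+2)$.

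By induction, the $\nabla^jR(x)$ with $j\leq k-2$, and hence the $k$--jet of $\tilde g$ in normal coordinates, are rational functions of the $k$--jet of $f$ and $O(k^2)$ further parameters. The $k$--jet of $g$ in a fixed chart depends in addition on the $(k+1)$--jet of a change of coordinates and on the $k$--jet of the conformal factor. Thus it lies in the image of a fixed smooth map from a manifold of dimension
\[
 (1+3+1)\,k^3/6+O(k^2).
\]
The space of $k$--jets of metrics at a point has dimension $6\,k^3/6+O(k^2)$.

Given $Y$, choose $k$ such that the difference of these dimensions exceeds $\dim Y+3$. By Thom's transversality theorem, for a comeager set of $\Gamma\in C^\infty(Y,\Met)$ the $k$--jet of $\Gamma(y)$ at $x$ avoids this image for every $(y,x)\in Y\times X$. Such a $\Gamma$ misses the exceptional metrics. \qed

\end{document}
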